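\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumitem,geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\sse}{\subseteq}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\pc}{\mathsf{p}_c}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
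\DeclareMathOperator{\cc}{cap}
\DeclareMathOperator{\cut}{cut}

\title[$p$-Hyperbolicity and Percolation]{$p$-Hyperbolicity and Characterizations of Percolation on Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Bernoulli percolation on a locally summable weighted graph has a supercritical phase whenever the $p$-capacities of the vertices are bounded away from zero for some $p>1$. This follows from a new strict convexity inequality for the $p$-capacity. We then characterize uniform percolation on arbitrary weighted graphs and show that, up to universal constants, its threshold depends only on the boundary weights of finite sets. We also find the optimal isoperimetric condition for percolation. As applications, isoperimetric dimension greater than one implies $\pc<1$ for bond percolation, as asked by Benjamini and Schramm; transitive graphs of degree $d$ and superlinear growth satisfy $\pc\le C/d$; and non-summable long-range percolation in dimension at least two survives truncation.
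\\[3mm]
\noindent 2020 {\em Mathematics Subject Classification.} Primary 60K35; Secondary 31C20; 31C45; 82B43.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(X,b)$ be a weighted graph over a countably infinite set $X$. A vertex may have infinitely many neighbors, provided that the weights of its edges are summable. For $p\in(1,\infty)$, the functional
\[
\E_p(f)=\frac12\sum_{x,y\in X}b(x,y)\abs{f(x)-f(y)}^p
\]
defines a capacity $\cc_p$, and a connected graph is $p$-parabolic or $p$-hyperbolic according to whether its vertices have zero or positive capacity. This classification goes back to Yamasaki \cite{Y77}. Adriani, Fischer and Setti \cite{AFS} recently gave many analytic characterizations of it for locally summable graphs, and their setting is our starting point.

For $p=2$, hyperbolicity means that the random walk is transient. The condition becomes weaker as $p$ decreases. For instance, $\ZZ^d$ is $p$-hyperbolic exactly when $p<d$, so hyperbolicity for \emph{some} $p>1$ is a way of saying that a graph has dimension greater than one. The purpose of this paper is to give this condition a probabilistic meaning.

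The relevant model is percolation, in which the edges are open independently with probabilities $1-e^{-\beta b(x,y)}$. Its first problem is to decide whether an infinite open cluster can occur for finite $\beta$, that is, whether $\beta_c<\infty$. For standard weights this is usually written $\pc<1$. Benjamini and Schramm \cite[Question~2]{BS96} asked whether isoperimetric dimension greater than one is enough. Positive answers under additional assumptions, including polynomial growth, are due to Kozma \cite{Ko07} and Teixeira \cite{Te16}. Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY} treated bounded degree graphs of dimension greater than four, and deduced that $\pc<1$ for all transitive graphs of superlinear growth.

The work closest to ours is that of Easo, Severo and Tassion \cite{EST}, on locally finite graphs with standard weights. They proved that uniform percolation is equivalent to an exponential bound on the number of minimal cutsets, and that this bound holds if $\inf_x\cc_2(x)>0$. This covers dimension greater than two. Their proof of the bound uses the random walk, and so it does not reach recurrent graphs.

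We show that every exponent $p>1$ works, on every locally summable graph:
\begin{equation}\label{eq:intro}
\beta_c\le \frac{3}{(2^{-1/p}-2^{-1})^p\,\inf_{x}\cc_p(x)}.
\end{equation}
The link between capacity and percolation is a guessing game from learning theory \cite{Li88}. A finite set $A$ is hidden, and one has to guess, vertex after vertex, whether a vertex belongs to $A$. Let $\Lambda$ be the least number of wrong guesses per unit of boundary weight of $A$ that can be guaranteed. A convexity inequality for $\cc_p$ bounds $\Lambda$, and a bound on $\Lambda$ forces percolation. The second step can be reversed: the parameter $\beta_*$ at which every vertex percolates with probability $1/2$ satisfies
\[
\Lambda/5\le\beta_*\le4\Lambda
\]
on \emph{every} graph. Hence two graphs on the same vertex set whose finite sets have comparable boundary weights have comparable thresholds, even if they share no edge.

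Besides the question of Benjamini and Schramm, the estimate \eqref{eq:intro} answers two questions that need its scaling in the weights: a conjecture of Easo and Hutchcroft \cite{EH} on transitive graphs of large degree, and the truncation question for long-range percolation \cite{SSV,FL06}. The area is moving quickly, and our account of these questions may miss very recent work. We regard Theorems~\ref{thm:main} and~\ref{thm:char} as the main contribution. They also apply to graphs that no isoperimetric criterion covers, see Example~\ref{ex:hier}.

Section~\ref{s:setting} contains the definitions. In Section~\ref{s:Peierls} we turn guessing rules into estimates for percolation, and in Section~\ref{s:cap} we prove the convexity inequality and \eqref{eq:intro}. The characterization follows in Section~\ref{s:Littlestone}. In Section~\ref{s:iso} we show by a separate argument that an isoperimetric profile $\psi$ forces percolation if $\sum_k1/\psi(2^k)<\infty$, and that this condition is optimal. Applications and examples are collected in Section~\ref{s:appl}, and the appendix provides a capacity estimate needed for one of them.

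\section{Setting the Stage}\label{s:setting}

\subsection{Graphs and Capacities}
A \emph{graph} $G=(X,b)$ consists of a countably infinite set $X$ and a symmetric function $b\colon X\times X\to[0,\infty)$ with $b(x,x)=0$ and $\sum_yb(x,y)<\infty$ for all $x$. We need neither a vertex measure nor connectedness. An \emph{edge} is an unordered pair $e=\set{x,y}$ with $b(e):=b(x,y)>0$. The weights are \emph{standard} if $b$ takes values in $\set{0,1}$. For finite $A\sse X$, let $\partial A$ be the set of edges with exactly one endpoint in $A$. Its total weight $b(\partial A)=\E_p(1_A)$ is finite. For finite $K$ we put
\[
\cut(K):=\inf\set{b(\partial A): K\sse A,\ A\text{ finite}}.
\]

Let $C_c(V)$ be the space of real functions on $X$ with finite support in $V$. As in \cite{AFS}, the \emph{$p$-capacity} of a finite set $K\sse V$ is
\[
\cc_p(K,V):=\inf\set{\E_p(f): f\in C_c(V),\ f=1\text{ on }K},\qquad \cc_p(K):=\cc_p(K,X).
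\]
By truncation, it suffices to consider $0\le f\le1$. The capacity is increasing in $K$ and decreasing in $V$ and in $p$. We omit braces around single vertices.

\begin{definition}
The graph is \emph{uniformly $p$-hyperbolic} if $\kappa_p:=\inf_{x\in X}\cc_p(x)>0$.
\end{definition}

\subsection{Percolation}
In percolation with \emph{intensities} $w\ge0$, each edge $e$ is open with probability $1-e^{-w(e)}$, independently of the others. For $w=\beta b$ we denote the law by $\PP_\beta$. We write $K\con L$ if an open path, possibly of length zero, joins $K$ to $L$, and $K\con\infty$ if $K$ meets an infinite open cluster. For finite $K$, the events $\set{K\ncon X\setminus V}$ increase to $\set{K\ncon\infty}$ as the finite set $V$ exhausts $X$.

Let $\beta_c$ be the infimum of all $\beta$ such that $\PP_\beta(x\con\infty)>0$ for some $x$. For standard weights, $\pc=1-e^{-\beta_c}$ is the critical probability of bond percolation. We also set
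\[
\theta(\beta):=\inf_{x\in X}\PP_\beta(x\con\infty),\qquad \beta_*:=\inf\set{\beta:\theta(\beta)\ge1/2},
\]
and say that $G$ \emph{percolates uniformly} if $\theta(\beta)>0$ for some $\beta<\infty$.

\subsection{Guessing Rules and Gauges}
A \emph{condenser} is a pair $(K,V)$ of finite, possibly empty, sets with $K\sse V\sse X$. A set $A$ \emph{fits} $(K,V)$ if $K\sse A\sse V$. Thus a condenser records partial knowledge of a hidden set. We say that $(K',V')$ \emph{refines} $(K,V)$ if $K\sse K'\sse V'\sse V$. A \emph{chain} is a finite sequence of condensers, each refining the one before. The next definition is a weighted form of Littlestone's mistake bound \cite{Li88}.

\begin{definition}
A \emph{guessing rule} assigns to each condenser $(K,V)$ a set $H(K,V)$ that fits it. A step of a chain from $(K,V)$ to $(K',V')$ is an \emph{error} if $H(K,V)$ does not fit $(K',V')$. The rule has \emph{rate} $\lambda\in(0,\infty)$ if, for every chain and every set $A$ fitting its last condenser, the number of errors is at most $\lambda\, b(\partial A)$. We denote by $\Lambda$ the infimum of all possible rates, with $\inf\emptyset=\infty$.
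\end{definition}

We construct rules from set functions that behave like capacities.

\begin{definition}
A \emph{gauge of rate} $\lambda\in(0,\infty)$ is a function $\Phi$ on condensers such that
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $0\le\Phi(K,V)\le\lambda\,b(\partial A)$ whenever $A$ fits $(K,V)$;
\item\label{G2} $\Phi$ does not decrease under refinement;
\item\label{G3} $\max\set{\Phi(K\cup z,V),\Phi(K,V\setminus z)}\ge\Phi(K,V)+1$ for all $z\in V\setminus K$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:gauge}
The following hold:
\begin{enumerate}[label=(\alph*)]
\item\label{gaugeA} If there is a gauge of rate $\lambda$, then $\Lambda\le\lambda$.
\item\label{gaugeB} We have $\Lambda>0$, and $\cut(x)\ge1/\Lambda$ for all $x\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{gaugeA}: Define
\[
H(K,V):=K\cup\set{z\in V\setminus K:\Phi(K,V\setminus z)\ge\Phi(K,V)+1}.
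\]
Suppose that $H=H(K,V)$ does not fit a refinement $(K',V')$. If there is $z\in H\setminus V'$, then $z\notin K$ and $\Phi(K',V')\ge\Phi(K,V\setminus z)\ge\Phi(K,V)+1$. Otherwise there is $z\in K'\setminus H$, and \ref{G3} gives $\Phi(K',V')\ge\Phi(K\cup z,V)\ge\Phi(K,V)+1$. So each error raises $\Phi$ by at least one. By \ref{G1} and \ref{G2}, the rule has rate $\lambda$.

\noindent\ref{gaugeB}: Take a rule of rate $\lambda$ and a finite set $A\ne\emptyset$. The chain $(\emptyset,A),(\emptyset,\emptyset)$ has no error because $b(\partial\emptyset)=0$. Hence $H(\emptyset,A)=\emptyset$. The chain $(\emptyset,A),(A,A)$ then has an error, and so $\lambda\,b(\partial A)\ge1$.
\end{proof}

\section{Characterizations of Uniform Percolation}\label{s:char}

\subsection{A Peierls-type estimate}\label{s:Peierls}
The Peierls argument takes a union bound over cutsets. We take one over the errors of a guessing rule instead. We search the boundary of the current guess for an open edge. The endpoints of such an edge lie on the same side of any closed cut, so the guess is wrong at one of them, and there are only two cases to follow.

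\begin{proposition}\label{prop:Peierls}
If $3\Lambda\le\beta<\infty$, then for every finite $K\sse X$,
\[
e^{-\beta\cut(K)}\le\PP_\beta(K\ncon\infty)\le\exp\Bigl(-\Bigl(\beta-\Lambda\log\frac{2e\beta}{\Lambda}\Bigr)\cut(K)\Bigr).
\]
In particular, $\beta_c\le3\Lambda$, $\beta_*\le4\Lambda$, and $\PP_\beta(K\ncon\infty)\le e^{-\beta\cut(K)/2}$ for $\beta\ge8\Lambda$.
\end{proposition}
\begin{proof}
The lower bound holds because all edges of $\partial A$ are closed with probability $e^{-\beta b(\partial A)}$.

The function $u\mapsto u-\log(2eu)$ increases on $[1,\infty)$ and is positive at $u=3$. We can therefore fix a rule whose rate $\lambda$ is so close to $\Lambda$ that
\[
\rho:=\frac{\lambda}{2\beta}<\frac12\qquad\text{and}\qquad\gamma:=(1-2\rho)\beta+\lambda\log\rho=\beta-\lambda\log\frac{2e\beta}{\lambda}>0.
\]
Fix also a finite set $K_0$. Let $Q_w(K,V)$ be the probability of $K\ncon X\setminus V$ in percolation with intensities $w$.

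\smallskip
\textit{Claim:} Let $0\le w\le\beta b$ and $s:=\sum_e(\beta b(e)-w(e))<\infty$. If $K\supseteq K_0$ and $(K,V)$ is the last condenser of a chain with $t$ errors, then
\[
Q_w(K,V)\le M:=\rho^t\exp\bigl((1-2\rho)s-\gamma\cut(K_0)\bigr).
\]

We use induction on $\abs{V\setminus K}$. Put $H=H(K,V)$ and $W=w(\partial H)<\infty$. We have $s+W\ge\beta b(\partial H)$. Since $H$ fits $(K,V)$, we also have $t\le\lambda b(\partial H)$ and $b(\partial H)\ge\cut(K_0)$. Thus
\begin{equation}\label{eq:terminal}
Me^{(1-2\rho)W}\ge\exp\bigl(\gamma\,b(\partial H)-\gamma\cut(K_0)\bigr)\ge1.
\end{equation}

Attach to the edges independent Poisson processes on $[0,1]$ with rates $w(e)$, and declare an edge open if it carries a point. With probability $e^{-W}$ there is no point on $\partial H$. Otherwise, the first point on $\partial H$ occurs at a time $\tau\in[0,1]$, with density $We^{-W\tau}$, on an edge $\set{x,y}$ with $x\in H$ and $y\notin H$. Given $\tau$ and this edge, the remaining points define a percolation $\omega'$ with intensities $(1-\tau)w$ on $\partial H$ and $w$ elsewhere. For these intensities, $s$ is replaced by $s+\tau W$.

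Suppose that $K\ncon X\setminus V$. As $\set{x,y}$ is open, we cannot have both $K\con x$ and $y\con X\setminus V$ in $\omega'$. Hence one of the following holds:
\begin{itemize}
\item $y\in V$, and $K\cup y\ncon X\setminus V$ in $\omega'$;
\item $x\notin K$, and $K\ncon X\setminus(V\setminus x)$ in $\omega'$.
\end{itemize}
If $K=V$, neither case is possible, which starts the induction. In general, we extend the chain by $(K\cup y,V)$ in the first case and by $(K,V\setminus x)$ in the second. Either step is an error and lowers $\abs{V\setminus K}$. So each case has conditional probability at most $\rho Me^{(1-2\rho)\tau W}$, and
\[
Q_w(K,V)\le e^{-W}+M\int_0^12\rho We^{-2\rho W\tau}\,d\tau=M+e^{-W}-Me^{-2\rho W}.
\]
By \eqref{eq:terminal} this is at most $M$, and the claim is proved.

\smallskip
Now take $K=K_0$, $w=\beta b$ and $t=0$. Letting $V$ exhaust $X$ and then $\lambda\to\Lambda$ gives the upper bound. The last assertions follow from Lemma~\ref{lem:gauge}~\ref{gaugeB} together with $3>\log(6e)$, $4-\log(8e)>\log2$, and $\log(2eu)\le u/2$ for $u\ge8$.
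\end{proof}

\subsection{The Capacity Perspective}\label{s:cap}
For $p=2$, a mistake bound by a constant times cut size times resistance is due to Herbster and Pontil \cite{HP06}. Herbster and Lever \cite{HL09} introduced guessing by minimizers of $\E_p$ for $1<p<2$. Their bound rests on the uniform convexity of $\ell^p$ and has order $b(\partial A)^{2/p}$, whereas Proposition~\ref{prop:Peierls} needs a linear bound. We obtain one by replacing the average of two test functions with a non-linear combination, given by a contraction of the plane onto a tripod. Set
\[
r_p:=2^{-1/p}-\tfrac12,
\]
which is positive precisely when $p>1$.

\begin{lemma}[Tripod inequality]\label{lem:tripod}
Let $p\in(1,\infty)$, let $(K,V)$ be a condenser and let $z\in V\setminus K$. Then
\[
\frac{\cc_p(K\cup z,V)+\cc_p(K,V\setminus z)}{2}\ge\cc_p(K,V)+r_p^p\,\cc_p(z,V\setminus K).
\]
\end{lemma}
\begin{proof}
Equip $\RR^2$ with the norm $\norm{(s,t)}=\bigl((\abs s^p+\abs t^p)/2\bigr)^{1/p}$. Consider the centers and radii
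\[
c_1=(0,0),\quad c_2=(1,1),\quad c_3=(0,1),\qquad R_1=R_2=\tfrac12,\quad R_3=r_p.
\]
Then $\norm{c_i-c_j}=R_i+R_j$ for $i\ne j$. So at any point, at most one of the functions $a_i(\xi):=(R_i-\norm{\xi-c_i})_+$ is positive. We claim that
\begin{equation}\label{eq:tripod}
\sum_{i=1}^3\abs{a_i(\xi)-a_i(\eta)}\le\norm{\xi-\eta},\qquad\xi,\eta\in\RR^2.
\end{equation}
Each $a_i$ is $1$-Lipschitz, so it is enough to treat the case where $a_i(\xi)>0$ and $a_j(\eta)>0$ with $i\ne j$. The sum then equals $\norm{c_i-c_j}-\norm{\xi-c_i}-\norm{\eta-c_j}$, and \eqref{eq:tripod} is the triangle inequality.

Let $u$ be a test function for $\cc_p(K,V\setminus z)$, and let $v$ be one for $\cc_p(K\cup z,V)$. The map $(u,v)\colon X\to\RR^2$ equals $c_1$ outside $V$, $c_2$ on $K$, and $c_3$ at $z$. Therefore
\[
g:=\tfrac12-a_1(u,v)+a_2(u,v)\qquad\text{and}\qquad h:=r_p^{-1}a_3(u,v)
\]
are test functions for $\cc_p(K,V)$ and $\cc_p(z,V\setminus K)$, respectively. Write $\nabla$ for the difference along a given edge. By \eqref{eq:tripod},
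\[
\abs{\nabla g}^p+r_p^p\abs{\nabla h}^p\le\bigl(\abs{\nabla g}+r_p\abs{\nabla h}\bigr)^p\le\tfrac12\bigl(\abs{\nabla u}^p+\abs{\nabla v}^p\bigr).
\]
We multiply by $b$, sum over the edges, and take the infimum over $u$ and $v$.
\end{proof}

This gives our first main result.

\begin{theorem}[Uniform $p$-hyperbolicity implies percolation]\label{thm:main}
Let $G$ be uniformly $p$-hyperbolic for some $p\in(1,\infty)$. Then
\[
\Lambda\le\frac1{r_p^p\kappa_p},\qquad\beta_c\le\frac3{r_p^p\kappa_p},\qquad\beta_*\le\frac4{r_p^p\kappa_p}.
\]
Moreover, for $\beta\ge8/(r_p^p\kappa_p)$ and all finite $K\sse X$,
\[
e^{-\beta\cut(K)}\le\PP_\beta(K\ncon\infty)\le e^{-\beta\cut(K)/2}.
\]
\end{theorem}
\begin{proof}
Put $\lambda=1/(r_p^p\kappa_p)$ and $\Phi=\lambda\cc_p$. Testing with $1_A$ gives \ref{G1}, and \ref{G2} is the monotonicity of the capacity. Since $\cc_p(z,V\setminus K)\ge\kappa_p$, Lemma~\ref{lem:tripod} gives \ref{G3}. Now apply Lemma~\ref{lem:gauge}~\ref{gaugeA} and Proposition~\ref{prop:Peierls}.
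\end{proof}

\begin{remark}
\begin{enumerate}[label=(\alph*)]
\item Uniformity cannot be dropped. The spherically symmetric tree with $2^{\lfloor\sqrt n\rfloor}$ vertices at level $n$ is $p$-hyperbolic for every $p>1$, by the area characterization in \cite[Section~3.8]{AFS}. It has $\pc=1$ by a first moment bound.
\item As $p\to1$, the constant $r_p^{-p}$ has order $1/(p-1)$, and this order is optimal for $\beta_*$. Take $\NN_0$ with $b(k,k+1)=1$ for $k<n$ and $b(k,k+1)=2^k$ for $k\ge n$, where $n\ge3$. Then $\beta_*\ge\log n$, while $\kappa_p\ge(n+1)^{1-p}\ge e^{-2}$ for $p=1+1/\log n$.
\end{enumerate}
\end{remark}

\subsection{A Littlestone-type characterization}\label{s:Littlestone}
Next we reverse Proposition~\ref{prop:Peierls}. The role of the capacity is now played by the free energy of an Ising interface. The resulting rule is in the spirit of the weighted majority vote of \cite{LW94}.

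\begin{lemma}\label{lem:Ising}
If $\theta(\beta)>0$, then there is a gauge of rate $2\beta/\log(1+\theta(\beta))$.
\end{lemma}
\begin{proof}
For finite $U$, let $k_U$ be the number of open clusters contained in $U$. Counting the sets that fit $(K,V)$ and have no open boundary edge, we get
\[
Z(K,V):=\sum_{K\sse A\sse V}e^{-2\beta b(\partial A)}=\mathbb E_{2\beta}\bigl[2^{k_{V\setminus K}}\,1_{\set{K\ncon X\setminus V}}\bigr].
\]
Let $\mu_U$ be the probability measure with density $2^{k_U}/Z(\emptyset,U)$ with respect to $\PP_{2\beta}$, and set
\[
\Psi(K,V):=-\log\mu_{V\setminus K}(K\ncon X\setminus V)=\log\frac{Z(\emptyset,V\setminus K)}{Z(K,V)}\ge0.
\]

Fix $V$, shrink $X\setminus V$ to one vertex, and merge parallel edges by adding their weights. By local summability, this gives a finite graph with finite weights. On this graph, for $U\sse V$, the measure $\mu_U$ is the random-cluster measure with cluster weight $2$, wired outside $U$. Given all other edges, $e$ is open with probability $1-e^{-2\beta b(e)}$ if its endpoints are already joined to each other or are both joined to $X\setminus U$. Otherwise it is open with probability $\tanh(\beta b(e))$. Since $1-e^{-t}\le\tanh t\le1-e^{-2t}$ for $t\ge0$, Holley's criterion \cite[Chapters~2 and~3]{Gr06} yields the stochastic ordering
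\begin{equation}\label{eq:Holley}
\PP_\beta\preceq\mu_U\preceq\mu_{U'}\preceq\PP_{2\beta},\qquad U'\sse U\sse V.
\end{equation}
If $A$ fits $(K,V)$, closing $\partial A$ separates $K$ from $X\setminus V$. Thus \eqref{eq:Holley} gives $\Psi(K,V)\le2\beta b(\partial A)$. Under refinement, the decreasing event $\set{K\ncon X\setminus V}$ shrinks and the measure increases, so $\Psi$ does not decrease.

Finally, let $z\in U:=V\setminus K$. The difference $k_U-k_{U\setminus z}$ is $0$ if $z\con X\setminus U$, and it is $1$ otherwise. By \eqref{eq:Holley},
\[
\frac{Z(\emptyset,U\setminus z)}{Z(\emptyset,U)}=\frac{1+\mu_U(z\con X\setminus U)}2\ge\frac{1+\theta(\beta)}2.
\]
As $Z(K\cup z,V)+Z(K,V\setminus z)=Z(K,V)$, it follows that
\[
e^{-\Psi(K\cup z,V)}+e^{-\Psi(K,V\setminus z)}=\frac{Z(K,V)}{Z(\emptyset,U\setminus z)}\le\frac{2\,e^{-\Psi(K,V)}}{1+\theta(\beta)}.
\]
So one of the two refinements raises $\Psi$ by at least $\log(1+\theta(\beta))$. Dividing $\Psi$ by this number gives the required gauge.
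\end{proof}

\begin{theorem}[Characterization of uniform percolation]\label{thm:char}
The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item\label{C1} The graph $G$ percolates uniformly.
\item\label{C2} $\theta(\beta)\to1$ as $\beta\to\infty$.
\item\label{C3} $\inf_x\cut(x)>0$, and for all large $\beta$ the bound $\PP_\beta(K\ncon\infty)\le e^{-\beta\cut(K)/2}$ holds for every finite $K$.
\item\label{C4} There is a gauge.
\item\label{C5} $\Lambda<\infty$.
\end{enumerate}
Moreover, every graph satisfies $\Lambda/5\le\beta_*\le4\Lambda$.
\end{theorem}
\begin{proof}
\ref{C1} $\implies$ \ref{C4}: This is Lemma~\ref{lem:Ising}.

\noindent\ref{C4} $\implies$ \ref{C5}: This is Lemma~\ref{lem:gauge}~\ref{gaugeA}.

\noindent\ref{C5} $\implies$ \ref{C3}: Use Lemma~\ref{lem:gauge}~\ref{gaugeB} and Proposition~\ref{prop:Peierls}.

\noindent\ref{C3} $\implies$ \ref{C2} $\implies$ \ref{C1}: Take $K$ to be a single vertex.

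The bound $\beta_*\le4\Lambda$ is part of Proposition~\ref{prop:Peierls}. If $\theta(\beta)\ge1/2$, then Lemmas~\ref{lem:Ising} and~\ref{lem:gauge} give $\Lambda\le2\beta/\log(3/2)\le5\beta$.
\end{proof}

The definition of $\Lambda$ involves the graph only through the numbers $b(\partial A)$. This yields a comparison principle for percolation.

\begin{corollary}[Comparison principle]\label{cor:comp}
Let $(X,b)$ and $(X,b')$ be graphs such that $b(\partial A)\le C\,b'(\partial A)$ for some $C>0$ and all finite $A$. Then $\beta_*(b')\le20\,C\,\beta_*(b)$.
\end{corollary}
\begin{proof}
A rule of rate $\lambda$ for $b$ has rate $C\lambda$ for $b'$. Apply Theorem~\ref{thm:char} to both graphs.
\end{proof}

The hypothesis holds, for instance, if for some $p$ the $p$-energy of $b$ is at most $C$ times that of $b'$ on $C_c(X)$.

\subsection{The Isoperimetric Perspective}\label{s:iso}
Let $\psi\colon\NN\to(0,\infty)$ be non-decreasing. We say that $G$ has \emph{profile} $\psi$ if $b(\partial A)\ge\psi(\abs A)$ for all finite $A\neq\emptyset$. The following standard rearrangement estimate connects profiles to capacities.

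\begin{lemma}\label{lem:rearr}
Let $G$ have profile $\psi$ and let $p\in(1,\infty)$. If $f_1\ge f_2\ge\ldots$ are the values of $0\le f\in C_c(X)$, listed with multiplicity, then
\[
f_n^p\le\E_p(f)\Bigl(\sum_{k\ge n}\psi(k)^{-1/(p-1)}\Bigr)^{p-1}.
\]
In particular, $G$ is uniformly $p$-hyperbolic if the series converges.
\end{lemma}
\begin{proof}
Enumerate $X$ according to the values of $f$, and let $A_k$ consist of the first $k$ vertices. The absolute difference of $f$ along an edge $e$ is the sum of $f_k-f_{k+1}$ over all $k$ with $e\in\partial A_k$. Hence $\E_p(f)\ge\sum_k\psi(k)(f_k-f_{k+1})^p$. Apply H\"older's inequality to $f_n=\sum_{k\ge n}(f_k-f_{k+1})$.
\end{proof}

So Theorem~\ref{thm:main} applies to every profile that grows like a power. To find the exact borderline, we use random contractions. Contracting random edges in order to control cuts is an idea of Karger \cite{KS96}, and we merge small classes first, as in Bor\r{u}vka's spanning tree algorithm. The next lemma shows that a small loss of intensity pays for one contraction.

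Suppose that $X$ is partitioned into finitely many \emph{classes}: a finite source, a cofinite sink, and some finite \emph{free} classes. We regard each class as a single vertex and consider percolation with locally summable intensities $w$.

\begin{lemma}[Contraction]\label{lem:contract}
Let $C$ be a free class with $W:=w(\partial C)\ge2$. Choose $e\in\partial C$ with probability $w(e)/W$, multiply $w$ on $\partial C$ by $1-2/W$, and merge $C$ into the class at the other end of $e$. On average over $e$, this does not increase the probability that source and sink are connected.
\end{lemma}
\begin{proof}
Merging has the same effect as declaring $e$ open. Condition on the edges outside $\partial C$. We may assume that they do not connect source and sink. Let $a\le a'$ be the total intensities of the edges from $C$ to the two open clusters of source and sink, in the appropriate order. Then $a\le W/2$ and $a'\le W$. A connection occurs exactly when $C$ has an open edge to each of these clusters. Put
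\[
F(s)=(1-e^{-sa})(1-e^{-sa'}),
\]
so that $F'=T_1+T_2$, where
\[
T_1(s)=ae^{-sa}(1-e^{-sa'}),\qquad T_2(s)=a'e^{-sa'}(1-e^{-sa}).
\]
With $t=1-2/W$, the connection probability is $F(1)$ before the operation and $F(t)+(T_1(t)+T_2(t))/W$ after it.

For $s\ge t$ we have $T_1(s)\ge e^{-(s-t)W/2}T_1(t)$ and $T_2(s)\ge e^{-(s-t)W}T_2(t)$. Integration gives
\[
W\bigl(F(1)-F(t)\bigr)\ge2(1-e^{-1})\,T_1(t)+(1-e^{-2})\,T_2(t).
\]
By convexity, $a(e^{ta'}-1)\ge a'(e^{ta}-1)$, which means that $T_1(t)\ge T_2(t)$. Since $1-2e^{-1}\ge e^{-2}$, the right-hand side above is at least $T_1(t)+T_2(t)$.
\end{proof}

\begin{theorem}[Optimal isoperimetric condition]\label{thm:iso}
Let $\Sigma:=\sum_{k\ge0}1/\psi(2^k)$.
\begin{enumerate}[label=(\alph*)]
\item\label{isoA} If $\Sigma<\infty$, then every graph with profile $\psi$ satisfies $\beta_*\le16\,\Sigma$.
\item\label{isoB} If $\Sigma=\infty$ and $\sup_n\psi(n^2)/\psi(n)<\infty$, then there is a connected graph with standard weights which has profile $c\psi$ for some $c>0$, and for which $\pc=1$.
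\end{enumerate}
\end{theorem}
\begin{proof}
\ref{isoA}: Let $\beta=16\,\Sigma$, and let $x\in V$ with $V$ finite. Start with $w=\beta b$, the source $\set x$, the sink $X\setminus V$, and all other vertices as free classes. Repeatedly apply Lemma~\ref{lem:contract} to a free class of least cardinality.

We check that $w\ge\beta b/2$ throughout. As long as this holds, the selected class $C$ has $W\ge\beta\psi(\abs C)/2\ge8$, and the step lowers $w(e)$ by at most $4b(e)/\psi(\abs C)$ for $e\in\partial C$. The class $C$ joins the source, the sink, or a free class that is at least as large. So when the class of a given vertex is selected for the $(k+1)$-th time, it has at least $2^k$ elements. An edge has two endpoints, and its total loss is thus at most $8\,\Sigma\,b(e)=\beta b(e)/2$.

At the end, only a source $A\ni x$ and the sink $X\setminus A$ remain. They are disconnected with probability $e^{-w(\partial A)}\le e^{-\beta\psi(1)/2}\le e^{-8}$. By Lemma~\ref{lem:contract}, $\PP_\beta(x\ncon X\setminus V)\le e^{-8}$. Let $V$ exhaust $X$.

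\smallskip
\noindent\ref{isoB}: If $\psi$ is bounded, the half-line is an example. Otherwise, put
\[
N_j=\#\set{k\ge0:\psi(2^k)\le2^j},\qquad L_j=2^{1+N_{j+1}-N_j}.
\]
Since $\Sigma=\infty$, we have $\sum_j2^{-j}(N_{j+1}-N_j)=\infty$. We define finite graphs $G_j$ with two terminals. Let $G_0$ be a single edge. Let $G_{j+1}$ consist of two strands in parallel, each made of $L_j$ copies of $G_j$ in series. Then $G_j$ has $M_j=2^{2j+N_j-N_0}$ edges, and its terminals are joined by $2^j$ edge-disjoint paths. Let $G$ consist of $G_0,G_1,G_2,\ldots$ in series.

Let $A\neq\emptyset$ be finite, and choose $j\ge1$ with $2^{j-1}\le b(\partial A)<2^j$. From $G_j$ onwards, $G$ is an infinite connected union of copies of $G_j$ glued at their terminals. None of these terminals lies in $A$, since otherwise $A$ would separate the terminals of some copy. So every copy that meets $A$ contains an edge of $\partial A$, and there are at most $2^j-1$ such copies. Each has at most $M_j$ non-terminal vertices, and at most $M_j$ vertices precede $G_j$. Hence
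\[
\abs A\le2^jM_j\le n^2,\qquad\text{where }n=\max\set{2^{3j+1},2^{N_j-1}}.
\]
By assumption, $\psi(2^k)$ grows at most polynomially in $k$. Together with the definition of $N_j$, this gives $\psi(n)\le C2^j$. Thus $\psi(\abs A)\le\psi(n^2)\le C'b(\partial A)$.

Now fix $\beta<\infty$, and let $q_j>0$ be the probability that the terminals of $G_j$ are disconnected. Then
\[
q_{j+1}=\bigl(1-(1-q_j)^{L_j}\bigr)^2\ge\tfrac14\min\set{1,L_jq_j}^2.
\]
If $L_jq_j<1$, this implies
\[
2^{-j-1}\log_2q_{j+1}\ge2^{-j}\log_2q_j+2^{-j}(N_{j+1}-N_j).
\]
This cannot hold for all large $j$, because $q_j\le1$. So $q_j\ge1/4$ infinitely often. By the Borel--Cantelli lemma, almost surely infinitely many of the $G_j$ are not crossed, and all clusters are finite.
\end{proof}

For example, a profile of order $\log n\,(\log\log n)^{1+\varepsilon}$ with $\varepsilon>0$ forces $\pc<1$, while one of order $\log n\,\log\log n$ does not.

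\section{Applications}\label{s:appl}

We begin with the question of Benjamini and Schramm. A graph has \emph{isoperimetric dimension greater than one} if it has profile $cn^\varepsilon$ for some $c,\varepsilon>0$.

\begin{corollary}\label{cor:BS}
Every graph of isoperimetric dimension greater than one percolates uniformly. For standard weights, $\pc<1$. If the degrees are also bounded, then the critical probability of site percolation is less than one as well.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:rearr} and Theorem~\ref{thm:main} with $p=1+\varepsilon/2$, or use Theorem~\ref{thm:iso}~\ref{isoA}. If all degrees are at most $d$, the site threshold is at most $1-(1-\pc)^d$, see \cite{GS98}.
\end{proof}

The question can also be read for site percolation, with the exterior vertex boundary $\partial_eA$ and no bound on the degrees. In that form the answer is negative.

\begin{example}
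Let $m_n=\lceil\sqrt{\log(n+1)}\,\rceil$. We arrange disjoint rays in blocks $n=1,2,\ldots$, where the $i$-th ray starts in block $i$. Block $n$ contains a segment of $m_n^3$ vertices from each of the first $n$ rays. It also contains $m_n$ \emph{hubs}, each adjacent to all vertices of these segments.

Let $A\ne\emptyset$ be finite and $s=\abs{\partial_eA}$. Every ray that meets $A\cup\partial_eA$ contains a vertex of $\partial_eA$, so there are at most $s$ such rays. In particular, $A$ contains no hub of a block $n>s$. If $A$ meets such a block, then all $m_n$ hubs lie in $\partial_eA$, and $A$ has at most $sm_n^3$ vertices there. These blocks contribute at most $s^4$ vertices to $A$, and the first $s$ blocks at most $Cs^3$. Thus $\abs{\partial_eA}\ge c\abs A^{1/4}$.

In site percolation with parameter $q\in(0,1)$, block $n$ cannot be crossed if all its hubs are closed and each segment has a closed vertex. These events are independent, and their probabilities are at least $(1-q)^{m_n}(1-nq^{m_n^3})=n^{-o(1)}$. So almost surely infinitely many occur, and there is no infinite cluster.
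\end{example}

The next statement was conjectured by Easo and Hutchcroft \cite{EH}. Its order is optimal, since $\pc\ge1/(d-1)$ for every graph of degree $d$.

\begin{corollary}\label{cor:trans}
There is a universal constant $C$ such that $\pc\le C/d$ for every connected vertex-transitive graph with standard weights, degree $d$ and superlinear volume growth.
\end{corollary}
\begin{proof}
Since $\pc\le\beta_c$, by Theorem~\ref{thm:main} it suffices to show that $\kappa_{3/2}\ge cd$ with a universal $c>0$. Tessera and Tointon \cite{TT} proved that there is a universal $c>0$ such that the simple random walk on any transient vertex-transitive graph never returns to its starting point with probability at least $c$. This probability equals $\kappa_2/d$, so $\kappa_{3/2}\ge\kappa_2\ge cd$ in the transient case. A recurrent transitive graph has linear or quadratic growth \cite[Section~5]{Wo00}, and the quadratic case is Lemma~\ref{lem:quadratic}.
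\end{proof}

We turn to the truncation question, which goes back to Sidoravicius, Surgailis and Vares \cite{SSV}, see also \cite{FL06}. B\"aumler \cite{Ba} answered it in dimension at least three under a symmetry assumption.

\begin{corollary}\label{cor:trunc}
Let $q\colon\ZZ^d\setminus\set0\to[0,1]$ be even, with $\sum_xq(x)=\infty$, and suppose that its support contains two linearly independent vectors. Open each pair $\set{x,y}$ with $0<\abs{x-y}\le N$ independently with probability $q(x-y)$. Then the probability that $0$ lies in an infinite cluster tends to $1$ as $N\to\infty$.
\end{corollary}
\begin{proof}
The model dominates $\PP_1$ for the weights $b_N(x,y)=q(x-y)1_{\set{0<\abs{x-y}\le N}}$. Let $p=5/4$. By Theorem~\ref{thm:main}, translation invariance and $\cut(0)\ge\cc_p(0)$, it is enough to show that $\cc_p(0)\to\infty$ as $N\to\infty$.

The two independent vectors partition $\ZZ^d$ into square lattices. By the isoperimetric inequality of $\ZZ^2$ and the subadditivity of the square root, $b_N$ has profile $c\sqrt n$ for all large $N$, with $c$ independent of $N$. Fix $M$, and suppose that $0\le f\in C_c(\ZZ^d)$ has $f(0)=1$ and $\E_p(f)\le M$ with respect to $b_N$. By Lemma~\ref{lem:rearr}, we have $f\ge1/2$ at no more than $n_M$ vertices, where $n_M$ does not depend on $N$. The edges at $0$ then give
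\[
M\ge2^{-p}\Bigl(\sum_{0<\abs x\le N}q(x)-n_M\Bigr),
\]
which is impossible for large $N$.
\end{proof}

Finally, the hierarchical lattice of Dyson shows that Theorem~\ref{thm:main} applies well below the isoperimetric borderline of Theorem~\ref{thm:iso}.

\begin{example}\label{ex:hier}
Let $X=\bigoplus_{k\ge1}\ZZ/2\ZZ$, and let $b(x,y)=\sqrt k\,4^{-k}$ if $k$ is the last coordinate in which $x$ and $y$ differ. The subgroup $A_k$ spanned by the first $k$ coordinates has $2^k$ elements, and $b(\partial A_k)\le C\sqrt{k+1}$. So every profile of this graph is $O(\sqrt{\log n})$.

Let $f\in C_c(X)$ with $f(0)=1$, and let $\bar f_k$ be the mean of $f$ over $A_k$. Jensen's inequality, applied to the edges between $A_{k-1}$ and $A_k\setminus A_{k-1}$, gives
\[
\E_p(f)\ge\frac14\sum_{k\ge1}\sqrt k\,\abs{\bar f_{k-1}-\bar f_k}^p.
\]
Here $\bar f_0=1$ and $\bar f_k\to0$. By H\"older's inequality and translation invariance, the graph is uniformly $p$-hyperbolic for $1<p<3/2$.
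\end{example}

\appendix
\section{Transitive Graphs of Quadratic Growth}

Estimates of the following kind belong to the theory developed in \cite{TT}. We give a direct proof of the case we need. Its second step is the averaging argument of Coulhon and Saloff-Coste \cite{CS93}.

\begin{lemma}\label{lem:quadratic}
There is a universal $c>0$ such that $\kappa_{3/2}\ge cd$ for every connected vertex-transitive graph with standard weights, degree $d$ and quadratic growth.
\end{lemma}
\begin{proof}
Let $v(r)$ be the number of vertices in a ball of radius $r$, and fix $o\in X$.

\textit{Step 1:} $v(r)\ge c\,d\,r^2$ for all $r\in\NN$.

By Trofimov's theorem \cite{Tr85}, $X$ has a partition into finite blocks, invariant under $\operatorname{Aut}(G)$, on which $\operatorname{Aut}(G)$ induces a finitely generated virtually nilpotent group with finite stabilizers. This group has quadratic growth, so it is virtually $\ZZ^2$. It therefore maps with finite kernel onto a plane crystallographic group $\Gamma$, whose translation subgroup $T\sse\RR^2$ has index at most $12$. The stabilizer of $o$ has finite image in $\Gamma$, which fixes a point $\xi\in\RR^2$. This gives an equivariant map $\pi\colon X\to\RR^2$ with $\pi(o)=\xi$.

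Let $S\sse\Gamma$ be the image of the set of automorphisms that move $o$ by at most one. It is a finite symmetric generating set containing the identity. Choose representatives of the cosets of $T$ in $S^{11}$. By Schreier's lemma, $T_0=T\cap S^{23}$ generates $T$. Also, each element of $S$ has the form $t\sigma$ with $t\in T_0$ and a representative $\sigma$. So for some $\sigma$ there is a set $F$ of at least $d/12$ neighbors of $o$ with $\pi(F)\sse\sigma\xi+T_0$.

Choose $t_1,t_2\in T_0$ with $\abs{\det(t_1,t_2)}$ maximal. By Cramer's rule, the elements of $T_0$ have coordinates in $[-1,1]$ in this basis. Lift $t_1,t_2$ to automorphisms $g_1,g_2$ that move $o$ by at most $23$. The sets $g_1^{3i}g_2^{3j}F$ with $0\le i,j\le k$ have disjoint images under $\pi$, and they lie within distance $138k+1$ of $o$. Thus $v(138k+1)\ge(k+1)^2d/12$ for all $k\ge0$, which proves Step~1.

\textit{Step 2:} the capacity bound.

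Let $p=3/2$ and $f\in C_c(X)$, and let $P_rf(x)$ be the mean of $f$ over the ball of radius $r$ around $x$. Choose a uniform vertex of this ball and a uniform geodesic to it from $x$. Repeating its endpoint if necessary, write the geodesic as $x=x_0,\ldots,x_r$. The graph is amenable, hence unimodular, so the mass transport principle \cite[Chapter~8]{LP16} applies. It shows that, for each $i$ and $z$, the probabilities of $x_i=z$ sum to one over the starting points $x$. Jensen's inequality now gives
\[
\norm{f-P_rf}_p^p\le r^p\sum_{z\in X}\max_{z'\sim z}\abs{f(z)-f(z')}^p\le2r^p\E_p(f).
\]
We also have $\norm{P_rg}_\infty\le v(r)^{-1/p}\norm g_p$ and $\norm{f-P_1f}_\infty\le(\E_p(f)/d)^{1/p}$. Put $R_k=P_1P_2\cdots P_{2^k}$. Then $R_kf\to0$ uniformly, and
\[
f=(f-P_1f)+\sum_{k\ge0}R_k(f-P_{2^{k+1}}f).
\]
Each $P_r$ is a contraction on $\ell^\infty$. By Step~1 and $p<2$, we conclude that
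\[
\norm f_\infty\le\E_p(f)^{1/p}\Bigl(d^{-1/p}+\sum_{k\ge0}2^{k+2}v(2^k)^{-1/p}\Bigr)\le C\bigl(\E_p(f)/d\bigr)^{1/p}.\qedhere
\]
\end{proof}

\end{document}
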